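\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\eu}{\widetilde{\chi}}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\dist}{dist}

\title[On homology growth in flag complexes]{On homology growth in flag complexes and a conjecture of Kalai and Meshulam}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We study graphs whose edge ideals have slowly growing multigraded Betti numbers. We prove that if these numbers are at most $C\cdot 2^{m^{1-\varepsilon}}$ in all multidegrees of total degree $m$, then the fractional chromatic number is bounded in terms of the clique number. From this we deduce, for flag complexes and in every degree $d$, the Kalai--Meshulam conjecture that homology growth $O(m^d)$ implies the fractional Helly property (the case $d=0$ is known). It suffices to bound Euler characteristics, and $O(m^d)$ can be relaxed to $o(m^{d+1})$, which is best possible.
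\end{abstract}
\maketitle

\section{Introduction}

Fix a field $K$ and a simple graph $G$ on $[n]$, and let $I(G)\subset S=K[x_1,\ldots,x_n]$ be the edge ideal of $G$. The independent sets of $G$ form a flag complex $\Delta=\Delta(G)$, and every flag complex arises in this way. Write $b(\Delta)$ for the sum of the reduced Betti numbers of $\Delta$ and $\eu(\Delta)$ for its reduced Euler characteristic. By Hochster's formula, for $W\subseteq[n]$ the induced subcomplex $\Delta[W]$ satisfies
\[
|\eu(\Delta[W])|\ \leq\ b(\Delta[W])\ =\ \sum_i\beta_{i,W}(S/I(G)).
\]
These numbers can be exponential in $|W|$. Kalai and Meshulam proposed to regard their rate of growth as a homological analogue of the shatter function of a set system, and conjectured that slow growth forces $\Delta$ to have large faces, that is, $S/I(G)$ to have large Krull dimension. The survey \cite{BK} gives the background.

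We treat two questions of this kind. Our answer to the first is the main tool for the second.

\medskip
(I) The first question is how slow growth affects colorings of $G$. The case of \emph{bounded} growth is the subject of conjectures of Kalai and Meshulam that are now theorems. Call an induced cycle \emph{ternary} if its length is divisible by $3$; triangles are included. Bonamy, Charbit and Thomass\'e \cite{BCT} showed that graphs without ternary cycles have bounded chromatic number. Chudnovsky, Scott, Seymour and Spirkl \cite{CSSS} showed that these are exactly the graphs with $|\eu(\Delta[W])|\leq1$ for all $W$. Scott and Seymour \cite{SSX} proved that any constant bound on $|\eu(\Delta[W])|$ bounds the chromatic number. We show that for the fractional chromatic number, nearly exponential growth can be allowed.

\begin{theorem}\label{thm:I}
For all $C\geq1$, $0<\varepsilon<1$ and $\omega\geq 2$ there is a constant $c$ with the following property. If $G$ has clique number at most $\omega$ and
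\[
|\eu(\Delta(G)[W])|\leq C\cdot 2^{|W|^{1-\varepsilon}}\qquad\text{for all } W\subseteq[n],
\]
then the fractional chromatic number of $G$ is at most $c$. In particular, $\dim S/I(G)\geq n/c$.
\end{theorem}

Our argument has a parallel in the approach of Abedelfatah and Nevo \cite{AN} to the connectivity of strands in the Betti table. They use Hochster's formula to turn a hypothesis on the Betti numbers in a given degree into a restriction on induced cycles in sets of that size, and then construct a forbidden cycle by hand. Here the restriction is on the number of short ternary cycles with no edges between them: $k$ such cycles give $|\eu|=2^k$. The theorem of \cite{SSX} supplies $k$ such cycles, but with no bound on their lengths, so it cannot contradict an unbounded growth condition. The main new step is a local-to-global inequality for the fractional chromatic number, Proposition~\ref{prop:global}, which deals with all lengths at once. The proof is in Section~\ref{sec:Proofs} and does not use the results of \cite{BCT,CSSS,SSX}.

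\medskip
(II) The second question is the following conjecture; see \cite[Conjecture~2.5]{BK}. As usual, $f_d$ counts the faces with $d+1$ vertices.

\begin{conjecture}[Kalai--Meshulam]\label{conj}
For all $d\geq0$ and $C,\alpha>0$ there is $\beta>0$ with the following property. Let $\Delta$ be a simplicial complex on $n$ vertices such that $b(\Delta[W])\leq C|W|^d$ for all nonempty $W$. If $f_d(\Delta)\geq\alpha\binom{n}{d+1}$, then $\Delta$ has a face with at least $\beta n$ vertices.
\end{conjecture}

The conclusion is called the fractional Helly property of degree $d$. Kalai and Meshulam also proposed a strong form, with $|\eu|$ in place of $b$. The property holds for $d$-Leray complexes, see \cite{AKMM}, and for nerves of set systems with dual shatter function $o(m^{d+1})$, by a theorem of Matou\v{s}ek \cite{Mat}. For work on a companion conjecture about sets in $\mathbb R^d$, see \cite{GHP,ABG}. For flag complexes, the case $d=0$ of the strong form follows from the theorems recalled in (I). To our knowledge, no case with $d\geq1$ was known for flag complexes. We prove all of them, under the same growth condition as in Matou\v{s}ek's theorem.

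\begin{theorem}\label{thm:II}
Let $d\geq0$, let $g$ be a function with $g(m)=o(m^{d+1})$, and let $0<\alpha\leq1$. There is $\beta>0$ with the following property. Let $\Delta$ be a flag complex on $n\geq d+1$ vertices such that $|\eu(\Delta[W])|\leq g(|W|)$ for all nonempty $W$. If $f_d(\Delta)\geq\alpha\binom{n}{d+1}$, then $\Delta$ has a face with at least $\beta n$ vertices.

In particular, Conjecture~\ref{conj} and its strong form hold for flag complexes, for every $d$ and over every field.
\end{theorem}

The proof is in Section~\ref{sec:App}. There we also show that the theorem fails if $o(m^{d+1})$ is replaced by $O(m^{d+1})$, or if flagness is dropped.

\section{Preliminaries}

Graphs are finite and simple. We often identify a set of vertices with the subgraph it induces. We write $N(v)$ for the set of neighbors of $v$, and $N[Y]$ for the union of $Y$ and all its neighbors. The ball $B_H(v,r)$ consists of the vertices at distance at most $r$ from $v$ in the graph $H$. Two sets of vertices are \emph{anticomplete} if they are disjoint and no edge joins them.

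The equality in the first display of the introduction is a consequence of the multigraded form of Hochster's formula.

\begin{theorem}[Hochster \cite{Ho}]
For all $W\subseteq[n]$ and $i\geq0$,
\[
\beta_{i,W}(S/I(G))=\dim_K\widetilde H_{|W|-i-1}(\Delta(G)[W];K).
\]
\end{theorem}

Put $\eu(G)=\eu(\Delta(G))=\sum_{F\in\Delta(G)}(-1)^{|F|-1}$, where the empty face is included. Then $|\eu|$ is multiplicative over disjoint unions of graphs, and a clique on $t$ vertices has $\eu=t-1$. The Mayer--Vietoris sequence for the deletion and the star of a vertex $v$ gives
\[
\eu(G)=\eu(G-v)-\eu(G-N[v]).
\]
For the path $P_m$ on $m$ vertices we get $\eu(P_{m+3})=-\eu(P_m)$, with $\eu(P_0)=-1$ and $\eu(P_2)=1$. This yields the well-known value for ternary cycles,
\begin{equation}\label{eq:cycle}
|\eu(C_{3k})|=|\eu(P_{3k-1})-\eu(P_{3k-3})|=2 .
\end{equation}

Call $G$ \emph{$p$-thin} if, for every $L\geq3$, it has at most $L^p$ pairwise anticomplete ternary cycles of length at most $L$. This property passes to induced subgraphs.

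\begin{lemma}\label{lem:thin}
\textup{(a)} For all $C\geq1$ and $0<\varepsilon<1$ there is $p$ such that every graph $G$ with $|\eu(G[W])|\leq C\cdot2^{|W|^{1-\varepsilon}}$ for all $W$ is $p$-thin.

\textup{(b)} If $G$ is $p$-thin and $L\geq3$, then there is a set $X$ of at most $L^{p+1}$ vertices such that $G-N[X]$ has no ternary cycle of length at most $L$.
\end{lemma}
\begin{proof}
(a) Take $k$ pairwise anticomplete ternary cycles of length at most $L$. By \eqref{eq:cycle}, $k\leq\log_2C+(kL)^{1-\varepsilon}$. Hence $k\leq\max\{2\log_2C,(2L)^{1/\varepsilon}\}$, and for large $p$ this is at most $L^p$ for all $L\geq3$.

(b) Let $X$ be the union of a maximal family of such cycles.
\end{proof}

For a set $Z$ of vertices, $\ph(Z)$ denotes the fractional chromatic number of the subgraph induced on $Z$, with $\ph(\emptyset)=0$. The function $\ph$ is monotone and subadditive, and on a union of pairwise anticomplete sets it equals the largest of its values on these sets. For any measure $\mu$, a nonempty set $Y$ contains an independent set of measure at least $\mu(Y)/\ph(Y)$. By linear programming duality, every nonempty $Z$ carries a probability measure under which each independent set has measure at most $1/\ph(Z)$. We call such a measure \emph{optimal} for $Z$, and extend it by zero outside $Z$.

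\begin{lemma}\label{lem:measure}
Let $\mu$ be optimal for $Z$.

\textup{(a)} For every set $Y$ we have $\ph(Z\setminus Y)\geq(1-\mu(Y))\ph(Z)$.

\textup{(b)} For every nonempty $Y\subseteq Z$ we have $\mu(N[Y])\geq\mu(Y)\,\ph(Z)/\ph(Y)$.
\end{lemma}
\begin{proof}
(a) We may assume that $Z\setminus Y\neq\emptyset$. It contains an independent set of measure at least $(1-\mu(Y))/\ph(Z\setminus Y)$, and this is at most $1/\ph(Z)$.

(b) An independent subset of $Y$ and one of $Z\setminus N[Y]$ have an independent union. Therefore
\[
\frac{\mu(Y)}{\ph(Y)}+\frac{1-\mu(N[Y])}{\ph(Z)}\leq\frac1{\ph(Z)}.\qedhere
\]
\end{proof}

We also need a special case of the product Ramsey theorem.

\begin{theorem}[{\cite[Section 5.1]{GRS}}]\label{thm:Ramsey}
There is an integer $t$ such that for every coloring of $\binom{[t]}2\times\binom{[t]}2$ with $81$ colors, there are $3$-element sets $I,J\subseteq[t]$ for which $\binom I2\times\binom J2$ is monochromatic.
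\end{theorem}

\section{Fractional colorings}\label{sec:Proofs}

For a nonempty graph $H$ put
\[
\ph_R(H)=\max_{v\in V(H)}\ph(B_H(v,R)).
\]
We first show that in a thin graph $\ph$ is almost attained on a ball of bounded radius. The proof combines ball growing, as in \cite{Aw}, with the repeated slicing into distance layers of Klein, Plotkin and Rao \cite{KPR}. Random paths were used to find induced minors in \cite{KL}. As in \cite[Counterexample 3.2]{AN}, the pieces are joined at vertices that are far apart, in order to exclude unwanted adjacencies.

\begin{proposition}\label{prop:global}
For every $p$ there is $R_0\geq10$ such that for every nonempty $p$-thin graph $G$ and every integer $R\geq R_0$,
\[
\ph(G)\leq e^{1/\sqrt R}\,\ph_R(G).
\]
\end{proposition}
\begin{proof}
Say that a nonempty graph $H$ is \emph{$R$-spread} if $\ph_R(H)<e^{-1/\sqrt R}\ph(H)$. We prove the following.

\smallskip
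$(*)$ If $H$ is $p$-thin and $R$-spread, where $R\geq R_0$, then some induced subgraph of $H$ is $R^2$-spread.
\smallskip

This suffices. Indeed, if $G$ were $R$-spread, repeated use of $(*)$ would give an $R'$-spread induced subgraph with $R'\geq|V(G)|$. But its balls of radius $R'$ are its connected components, so it satisfies $\ph_{R'}=\ph$.

Let $t$ be as in Theorem~\ref{thm:Ramsey}, and set
\[
w=\lfloor R/5\rfloor,\qquad L=12R^2,\qquad\delta=e^{-\sqrt R/4}.
\]
Choose $R_0\geq10$ so that for all $R\geq R_0$,
\begin{gather}
(1-L^{p+1}\delta)\bigl(e^{-1/R}(1-1/w)\bigr)^t\geq e^{-1/(2\sqrt R)},\label{eq:loss}\\
t^3(R^2+1)\delta<1.\label{eq:prob}
\end{gather}
This is possible because the left side of \eqref{eq:loss} is $1-O(1/R)$. Suppose that $(*)$ fails for $H$. Then
\begin{equation}\label{eq:control}
\ph_{R^2}(J)\geq e^{-1/R}\ph(J)\quad\text{for every nonempty induced subgraph $J$ of $H$.}
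\end{equation}

Step 1: Let $Z\subseteq V(H)$ satisfy $\ph(Z)\geq e^{-1/(2\sqrt R)}\ph(H)$, and let $\mu$ be optimal for $Z$. Then $\mu(B_H(v,R/2))\leq\delta$ for every $v\in V(H)$.

Proof: for $j\leq R$, the set $Y=Z\cap B_H(v,j)$ has $\ph(Y)\leq e^{-1/(2\sqrt R)}\ph(Z)$, since $H$ is $R$-spread. By Lemma~\ref{lem:measure}(b),
\[
\mu(B_H(v,j+1))\geq e^{1/(2\sqrt R)}\mu(B_H(v,j)).
\]
Apply this for $j=\lfloor R/2\rfloor,\ldots,R-1$, which is at least $R/2$ times, and use $\mu(B_H(v,R))\leq1$.

\smallskip
Step 2: There are induced subgraphs $H\supseteq H_1\supseteq\cdots\supseteq H_{t+1}$ and vertices $x_i\in V(H_i)$, $i\in[t]$, such that:
\begin{itemize}
\item[(i)] $H_1$ has no ternary cycle of length at most $L$;
\item[(ii)] the numbers $\dist_{H_i}(x_i,u)$, for $u\in V(H_{i+1})$, are at most $R^2$, and any two of them differ by at most $w-2$;
\item[(iii)] $\ph(H_{t+1})\geq e^{-1/(2\sqrt R)}\ph(H)$.
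\end{itemize}

Proof: let $H_1=H-N[X]$, with $X$ as in Lemma~\ref{lem:thin}(b). By Step 1 with $Z=V(H)$, the set $N[X]$ has measure at most $L^{p+1}\delta$. So Lemma~\ref{lem:measure}(a) gives $\ph(H_1)\geq(1-L^{p+1}\delta)\ph(H)$.

Given $H_i$, use \eqref{eq:control} to choose $x_i$ such that $B=B_{H_i}(x_i,R^2)$ satisfies $\ph(B)\geq e^{-1/R}\ph(H_i)$. Partition $B$ according to the residue of $\dist_{H_i}(x_i,\cdot)$ modulo $w$. Under an optimal measure for $B$, some class has measure at most $1/w$. Delete this class, and let $H_{i+1}$ be a component of the remainder on which $\ph$ is largest. Then (ii) holds, and $\ph(H_{i+1})\geq(1-1/w)\ph(B)$ by Lemma~\ref{lem:measure}(a). Now (iii) follows from \eqref{eq:loss}.

\smallskip
Step 3: Put $Z=V(H_{t+1})$. For $z\in Z$ and $i\in[t]$, fix a shortest path $P_i(z)$ from $z$ to $x_i$ in $H_i$. There are $z_1,\ldots,z_t\in Z$ such that
\begin{equation}\label{eq:far}
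\dist_{H_1}(z_a,P_i(z_b))>R/2\qquad\text{for all $i$ and all $a\neq b$.}
\end{equation}

Proof: choose $z_1,\ldots,z_t$ independently according to an optimal measure for $Z$. Fix $i$ and $a\neq b$, and condition on $z_b$. The path $P_i(z_b)$ has at most $R^2+1$ vertices. By (iii) and Step 1, the probability that $z_a$ is within distance $R/2$ of it in $H$ is at most $(R^2+1)\delta$. By \eqref{eq:prob}, with positive probability none of these events occurs. Distances in $H_1$ are at least as large as in $H$.

\smallskip
Step 4: We now build a $t\times t$ array inside $H_1$. Since $x_i$ lies on every $P_i(z_b)$, \eqref{eq:far} gives $\dist_{H_1}(z_a,x_i)>w$ for all $i,a$. Traverse $P_i(z_a)$ from $z_a$ to $x_i$, and let $v_{ia}$ be its last vertex in $B_{H_1}(z_a,w)$. Thus $v_{ia}\neq x_i$ and $\dist_{H_1}(z_a,v_{ia})=w$. Let $T_{ia}$ be the part of the path strictly after $v_{ia}$, and put
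\[
D_a=B_{H_1}(z_a,w-1),\qquad T_i=\bigcup_{a\in[t]}T_{ia}.
\]
The sets $D_a$ and $T_i$ are connected, and $v_{ia}$ has a neighbor in each of them. Moreover:
\begin{itemize}
\item[(a)] the sets $D_a\cup\{v_{1a},\ldots,v_{ta}\}$, $a\in[t]$, are pairwise anticomplete;
\item[(b)] the sets $T_i\cup\{v_{i1},\ldots,v_{it}\}$, $i\in[t]$, are pairwise anticomplete;
\item[(c)] every $D_a$ is anticomplete to every $T_i$.
\end{itemize}

Proof: the $a$th set in (a) lies in $B_{H_1}(z_a,w)$, and for $a\neq b$ we have $\dist_{H_1}(z_a,z_b)>R/2\geq2w+1$. This gives (a).

Let $u$ be in the $i$th set in (b). It occurs on some $P_i(z_a)$ at least $w$ steps after $z_a$, so $\dist_{H_i}(x_i,u)\leq\dist_{H_i}(x_i,z_a)-w$. By (ii), this is smaller by at least $2$ than the distance in $H_i$ from $x_i$ to any vertex of $H_{i+1}$. Hence $u$ is anticomplete to $H_{i+1}$, which contains the $j$th set for every $j>i$. This gives (b).

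Finally, every vertex of $T_{ib}$ is at distance at least $w+1$ from $z_a$ in $H_1$. For $b=a$ this follows from the choice of $v_{ia}$, and for $b\neq a$ from \eqref{eq:far}. This gives (c).

\smallskip
Step 5: $H_1$ has a ternary cycle of length at most $L$.

Proof: for $i\neq j$, let $\ell_a(i,j)$ be the length of a shortest path from $v_{ia}$ to $v_{ja}$ with interior in $D_a$. For $a\neq b$, let $m_i(a,b)$ be the length of a shortest path from $v_{ia}$ to $v_{ib}$ with interior in $T_i$. These paths are induced. Going through $z_a$ or $x_i$ shows that $\ell_a(i,j)\leq2w$ and $m_i(a,b)\leq2R^2$. For $i<j$ and $a<b$, color $(\{i,j\},\{a,b\})$ by
\[
\bigl(\ell_a(i,j),\ \ell_b(i,j),\ m_i(a,b),\ m_j(a,b)\bigr)\bmod3 .
\]
Apply Theorem~\ref{thm:Ramsey} and relabel, preserving the order, so that $I=J=\{1,2,3\}$. The index $2$ is the smaller element of one pair and the larger element of another. So for indices in $\{1,2,3\}$, all the $\ell_a(i,j)$ are congruent modulo $3$, and so are all the $m_i(a,b)$. Join
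\[
v_{11},\ v_{21},\ v_{22},\ v_{32},\ v_{33},\ v_{13},\ v_{11}
\]
in this order by shortest paths through $D_1,T_2,D_2,T_3,D_3,T_1$, respectively. By (a), (b) and (c) the result is an induced cycle. Its length is divisible by $3$ and is at most $6w+6R^2\leq L$.

Step 5 contradicts (i), so $(*)$ holds.
\end{proof}

It remains to treat graphs in which balls of bounded radius account for $\ph$. Say that $G$ is \emph{$\rho$-controlled} if $\ph_\rho(J)\geq\ph(J)/2$ for every nonempty induced subgraph $J$ of $G$. The next lemma and proposition adapt the method that Scott and Seymour developed for the analogous condition on the chromatic number \cite{SSIV,SSX}. In particular, the device of ordering a distance layer by first parents, so as to find an edge preceding a large connected set, is taken from their work. We need fractional versions, so we give full proofs.

For fixed $\rho$, a \emph{rooted set} is a pair $(x,X)$ with $x\in X$ such that every vertex of $X$ is within distance $6\rho$ of $x$ in $G[X]$. Its \emph{layers} $L_0,L_1,\ldots$ are the sets of vertices at distance $0,1,\ldots$ from $x$ in $G[X]$.

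\begin{lemma}\label{lem:switch}
Let $G$ be triangle-free and $\rho$-controlled, let $c\geq1$, and let $(x,X)$ be a rooted set with $\ph(X)\geq40c$. Then there are an integer $2\leq r\leq6\rho$, a rooted set $(x',X')$ with $X'\subseteq L_r$ and $\ph(X')\geq c$, and induced paths $P,P'$ from $x$ to $x'$ in $G[X]$, of lengths $r$ and $r+1$, such that $(P\cup P')\setminus\{x'\}$ is anticomplete to $X'\setminus\{x'\}$.
\end{lemma}
\begin{proof}
Layers of the same parity are pairwise anticomplete, so $\ph(L_r)\geq20c$ for some $r$. Since $L_0$ and $L_1$ are independent, $r\geq2$. Order $L_{r-1}$ linearly, and for $u\in L_r$ let $y(u)$ be the first neighbor of $u$ in $L_{r-1}$. Say that $u'$ is \emph{later} than $u$ if $y(u')$ comes after $y(u)$. Then $y(u)$ has no neighbor later than $u$. The fibers of $y$ are independent, because $G$ is triangle-free.

Call $u\in L_r$ \emph{active} if there is a set $Y\subseteq L_r$ with $u\in Y$ and $\ph(Y)\geq4c$, all of whose other vertices are later than $u$ and within distance $4\rho$ of $u$ in $G[Y]$.

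We claim that the set of inactive vertices has $\ph<18c$. Otherwise the graph it induces has a ball $B$ of radius $\rho$ with $\ph(B)\geq9c$. Let $E$ be the intersection of $B$ with the first fiber of $y$ that meets it. Then $\ph(B\setminus E)\geq8c$, so $G[B\setminus E]$ has a ball $Q$ of radius $\rho$ with $\ph(Q)\geq4c$. Take a shortest path from $E$ to $Q$ in $G[B]$. It has length at most $2\rho$, and only its first vertex $u$ is in $E$. The union of this path and $Q$ shows that $u$ is active, a contradiction.

Hence the set of active vertices has $\ph>2c$, and so contains an edge $uu'$. We may assume that $u'$ is later than $u$. Let $Y$ be a set showing that $u'$ is active. The set $N(u)\cup N(u')$ is a union of two independent sets. So the graph induced on $Y\setminus(N(u)\cup N(u'))$ has $\ph\geq2c$, and has a ball $Q$ of radius $\rho$ with $\ph(Q)\geq c$. Take a shortest path from $\{u,u'\}$ to $Q$ in $G[Y\cup\{u\}]$. Its length is between $2$ and $4\rho$. Let $x'$ be its first vertex, let $x''$ be the other element of $\{u,u'\}$, and let $X'$ be the union of the path and $Q$. Then $(x',X')$ is a rooted set.

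The vertex $x''$ is anticomplete to $X'\setminus\{x'\}$. Indeed, it is not adjacent to the second vertex of the path as $G$ is triangle-free, nor to the subsequent ones by minimality, nor to $Q$. All vertices of $X'\setminus\{x'\}$ are later than both $x'$ and $x''$, so they are not adjacent to $y(x')$ or $y(x'')$. They also have no neighbors in $L_0\cup\cdots\cup L_{r-2}$.

Let $P$ be a shortest path in $G[X]$ from $x$ to $y(x')$, followed by $x'$. Let $P'$ be a shortest path in $G[X]$ from $x$ to $y(x'')$, followed by $x''$ and $x'$. Both are induced, since $y(x'')$ is not adjacent to $x'$, and they have the required properties.
\end{proof}

\begin{proposition}\label{prop:local}
For every $\rho\geq1$ there is $c(\rho)$ such that every $\rho$-controlled graph $G$ with no ternary cycle of length at most $32\rho$ has $\ph(G)\leq c(\rho)$.
\end{proposition}
\begin{proof}
Note that $G$ has no triangle and no induced $6$-cycle, and that the hypotheses pass to induced subgraphs. Put $M=64\cdot40^3\rho$.

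\smallskip
Step 1: If $\tau\geq1$ and $\ph_2(G)\leq\tau$, then $\ph(G)\leq M\tau$.

Proof: suppose not, and let $X_0$ be a ball of radius $\rho$, with center $x_0$, such that $\ph(X_0)>M\tau/2$. Three applications of Lemma~\ref{lem:switch} give rooted sets $(x_j,X_j)$ and paths $P_j,P_j'$ from $x_{j-1}$ to $x_j$, for $j=1,2,3$, with $X_j\subseteq X_{j-1}\setminus\{x_{j-1}\}$ and $\ph(X_3)>32\rho\tau$. Either of $P_2,P_2'$ followed by either of $P_3,P_3'$ is an induced path from $x_1$ to $x_3$. The lengths of these paths are three consecutive integers between $4$ and $12\rho+2$. All of them lie in the set
\[
A=P_2\cup P_2'\cup P_3\cup P_3'\subseteq X_1,
\]
which has at most $32\rho$ vertices.

The vertices within distance $2$ of $A$ in $G$ form a set with $\ph\leq32\rho\tau$. So some $z\in X_3$ is at distance at least $3$ from $A$. Let $L_0,L_1,\ldots$ be the layers of $(x_0,X_0)$, with $X_1\subseteq L_r$. Let $y'\in L_{r-1}$ be a neighbor of $z$, and let $y\in L_{r-1}$ be the neighbor of $x_1$ on $P_1$. Then $y'$ has no neighbor in $A$, and $y$ has no neighbor in $X_1\setminus\{x_1\}$. By Lemma~\ref{lem:switch}, $X_3\setminus\{x_3\}$ is anticomplete to $A\setminus\{x_3\}$. Therefore
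\[
U=(X_3\setminus\{x_3\})\cup\{y,y'\}\cup L_0\cup\cdots\cup L_{r-2}
\]
is anticomplete to $A\setminus\{x_1,x_3\}$.

Going from $x_3$ through $z,y',x_0,y$ to $x_1$ gives a walk of length at most $18\rho$ with interior in $U$. Take a shortest path from $x_3$ to $x_1$ with interior in $U$. It closes each of the above paths in $A$ to an induced cycle of length at most $32\rho$. One of these cycles is ternary, a contradiction.

\smallskip
Step 2: For every vertex $x$, the set $F$ of vertices at distance exactly $2$ from $x$ contains no $5$-cycle.

Proof: suppose it contains one. For $u\in F$ put $\pi(u)=N(u)\cap N(x)$, a nonempty set. Label the cycle $u_0u_1u_2u_3u_4$ so that $|\pi(u_0)|$ is smallest. If $\pi(u_0)\not\subseteq\pi(u_2)$, then there are $y\in\pi(u_0)\setminus\pi(u_2)$ and $y'\in\pi(u_2)\setminus\pi(u_0)$. As $G$ is triangle-free, the $6$-cycle $x\,y\,u_0\,u_1\,u_2\,y'$ is then induced, which is impossible. So $\pi(u_0)\subseteq\pi(u_2)$, and by symmetry $\pi(u_0)\subseteq\pi(u_3)$. Thus $u_2$ and $u_3$ have a common neighbor, which gives a triangle.

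\smallskip
Step 3: We have $\ph(G)\leq M(2M+2)$.

Proof: since $G[F]$ has no triangle and no $5$-cycle, its balls of radius $2$ are bipartite. Step 1 for $G[F]$ gives $\ph(F)\leq2M$. Hence $\ph_2(G)\leq2M+2$, and we apply Step 1 to $G$.
\end{proof}

Combining the two propositions gives the following statement, which implies Theorem~\ref{thm:I} by Lemma~\ref{lem:thin}(a).

\begin{theorem}\label{thm:thin}
For every $p$ and $\omega\geq2$ there is $c(p,\omega)$ such that every $p$-thin graph $G$ with clique number at most $\omega$ has $\ph(G)\leq c(p,\omega)$.
\end{theorem}
\begin{proof}
Fix an integer $\rho\geq R_0$, with $R_0$ as in Proposition~\ref{prop:global}. Since $e^{1/\sqrt\rho}\leq2$, every $p$-thin graph is $\rho$-controlled. Take $X$ as in Lemma~\ref{lem:thin}(b) with $L=32\rho$. By Proposition~\ref{prop:local}, $\ph(G-N[X])\leq c(\rho)$. Each neighborhood $N(v)$ has clique number at most $\omega-1$. So, by induction on $\omega$ starting from $c(p,1)=1$,
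\[
\ph(G)\leq c(\rho)+(32\rho)^{p+1}\bigl(1+c(p,\omega-1)\bigr).\qedhere
\]
\end{proof}

Our proof of Proposition~\ref{prop:global} depends on optimal measures, so it leaves the following question open.

\begin{problem}
Does Theorem~\ref{thm:I} hold for the ordinary chromatic number?
\end{problem}

\section{Application to the fractional Helly problem}\label{sec:App}

To deduce Theorem~\ref{thm:II} we must remove the bound on the clique number. We first show that a thin graph without a large independent set has many cliques. A counting argument of a standard kind (compare \cite{Hol}) then yields $d+1$ pairwise anticomplete cliques. An \emph{ordered $t$-clique} is a sequence of $t$ pairwise adjacent vertices.

\begin{proposition}\label{prop:cliques}
For every $p$ and $t\geq1$ there is $0<\eta_t\leq1$ such that every $p$-thin graph on $m$ vertices has an independent set of size at least $\eta_tm$ or at least $\eta_tm^t$ ordered $t$-cliques.
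\end{proposition}
\begin{proof}
Put $\gamma=1/(8\cdot3^{p+1})$ and $\eta_1=1$, and for $t\geq2$ define
\[
\eta_t=\min\Bigl\{\frac1{4c(p,2)},\ \frac{\eta_{t-1}\gamma^{t-1}}2\Bigr\}.
\]
We use induction on $t$, the case $t=1$ being trivial. If $\gamma m\leq1$, a single vertex is a large enough independent set. So let $\gamma m>1$, and let $U$ be the set of vertices of degree less than $\gamma m$.

Suppose that $|U|\geq m/2$. Apply Lemma~\ref{lem:thin}(b) to $U$ with $L=3$. The resulting set $X\subseteq U$ has $|N[X]|\leq3^{p+1}\cdot2\gamma m=m/4$. Thus $U\setminus N[X]$ is triangle-free and has at least $m/4$ vertices. By Theorem~\ref{thm:thin} it contains an independent set of size at least $m/(4c(p,2))$.

Otherwise, at least $m/2$ vertices have degree at least $\gamma m$. Apply the induction hypothesis to their neighborhoods. Either one of these contains an independent set of size at least $\eta_{t-1}\gamma m$, or each contains at least $\eta_{t-1}(\gamma m)^{t-1}$ ordered $(t-1)$-cliques. Both alternatives give the assertion.
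\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:II}]
Write $\Delta=\Delta(G)$. We have $g(m)\leq C\cdot2^{\sqrt m}$ for some $C\geq1$, so $G$ is $p$-thin for some $p$ depending only on $g$. Since $g(m)=o(m^{d+1})$, there is $t\geq2$ with
\[
(t-1)^{d+1}>g((d+1)t).
\]
The union of $d+1$ pairwise anticomplete $t$-cliques has $|\eu|=(t-1)^{d+1}$, so $G$ contains no such family of cliques. Let $\eta=\eta_t$ be as in Proposition~\ref{prop:cliques}, and define
\[
\alpha_0=\frac{\alpha}{(d+1)^{d+1}},\qquad
\alpha_{j+1}=\eta\Bigl(\frac{\alpha_j}2\Bigr)^{t+1},\qquad
\beta=\frac{\eta\,\alpha_d}2 .
\]
The sequence $\alpha_j$ is decreasing. Suppose that $G$ has no independent set of size at least $\beta n$.

For $0\leq j\leq d+1$, let $E_j$ be the set of sequences
\[
(Q_1,\ldots,Q_j,v_{j+1},\ldots,v_{d+1})
\]
with pairwise anticomplete entries, where the $Q_i$ are ordered $t$-cliques and the $v_i$ are vertices. We claim that $E_j$ has density at least $\alpha_j$ in $[n]^{jt+d+1-j}$. For $j=0$ this holds because
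\[
|E_0|=(d+1)!\,f_d(\Delta)\geq\alpha\, n(n-1)\cdots(n-d)\geq\alpha_0n^{d+1}.
\]

Assume the claim for some $j\leq d$. For each choice of all coordinates other than $v_{j+1}$, let $U$ be the set of values of $v_{j+1}$ that complete it to a member of $E_j$. The average of $|U|$ is at least $\alpha_jn$. So $|U|\geq\alpha_jn/2$ for a proportion at least $\alpha_j/2$ of the choices. For such a choice $\eta|U|\geq\beta n$, and Proposition~\ref{prop:cliques} shows that $U$ contains at least $\eta(\alpha_jn/2)^t$ ordered $t$-cliques. Each of them, taken as $Q_{j+1}$, gives a member of $E_{j+1}$. This proves the claim for $j+1$.

In particular $E_{d+1}\neq\emptyset$, contrary to the choice of $t$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:II} fails for $g(m)=m^{d+1}$. Without flagness it fails even for $g\equiv1$.
\end{remark}
\begin{proof}
Let $G$ be a disjoint union of $d+1$ cliques of size $n/(d+1)$. Then $|\eu(G[W])|\leq|W|^{d+1}$ for all nonempty $W$, and $f_d(\Delta(G))=(n/(d+1))^{d+1}$, but every face has at most $d+1$ vertices.

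The second example is a simplicial version of the iterated not-all-equal function of Nisan and Szegedy \cite{NS}. Fix an odd $q\geq d+3$, and let $\Gamma_0$ be a point. The vertex set of $\Gamma_{k+1}$ is that of $q$ disjoint copies of $\Gamma_k$. Its faces are the unions $F_1\cup\cdots\cup F_q$, where $F_i$ is a face of the $i$th copy and at least one $F_i$ is empty. By induction, $\Gamma_k$ has $q^k$ vertices, its faces have at most $(q-1)^k$ vertices, and every set of at most $q-1$ vertices is a face.

Let $W$ be a set of vertices of $\Gamma_{k+1}$, with parts $W_1,\ldots,W_q$, and put $a_i=-\eu(\Gamma_k[W_i])$. As $q$ is odd,
\[
-\eu(\Gamma_{k+1}[W])=\prod_ia_i-\prod_i(a_i-1)=\prod_ia_i+\prod_i(1-a_i).
\]
By induction, $-\eu$ takes only the values $0$ and $1$ on the induced subcomplexes of every $\Gamma_k$. So for $k\geq1$ the hypotheses other than flagness hold with $\alpha=1$, while $(q-1)^k/q^k\to0$.
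\end{proof}

\end{document}
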